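\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=0.9in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\tO}{\widetilde O}
\newcommand{\cK}{\mathcal K}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\nn}[1]{[\![#1]\!]}

\title{From FPUT to KdV beyond wave breaking}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study a chain of $N$ anharmonic oscillators on a ring, started from a smooth profile of amplitude $N^{-\gamma}$. For $\gamma<2$ the profile breaks and a dispersive shock forms. We prove that for $6/7<\gamma<2$, up to any multiple of the breaking time, the two sound modes are described in the weak topology by two KdV equations with vanishing dispersion, coupled only through their masses. This range contains the scaling $\gamma=1$ of the experiment of Fermi, Pasta, Ulam and Tsingou. As a consequence, the chain does not follow the entropy solution. The proof rests on a stability principle for KdV with small dispersion which loses no exponential factor and may be of use elsewhere.
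\end{abstract}

\section{Introduction}

A long wave in a Newtonian particle system obeys a hyperbolic conservation law as long as it is smooth. What it does after breaking depends on where the microscopic dynamics puts the energy that a shock would dissipate. Rigorous answers have essentially been confined to integrable models. This article gives one for a general nearest-neighbour chain with a cubic anharmonicity, in a weakly nonlinear regime.

\subsection{The FPUT chain}

Consider $N$ oscillators whose initial strain and velocity vary on the scale of the whole chain and have size $N^{-\gamma}$. For $\gamma=2$, nonlinearity and dispersion balance, and the chain is approximated by two Korteweg--de Vries (KdV) equations, as proposed by Zabusky and Kruskal \cite{ZK}. This was proved by Schneider and Wayne \cite{SW} on the line and by Bambusi and Ponno \cite{BP} on the ring. Rougher data are treated in \cite{HKY,KY,KL} and longer times in \cite{HJ}; see also the survey \cite{BCM}.

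For $\gamma<2$ the nonlinearity dominates. The wave breaks at a time of order $N^{1+\gamma}$ and develops of the order of $M=N^{1-\gamma/2}$ oscillations. The experiment of \cite{FPU}, with displacements of order one and a fixed potential, corresponds to $\gamma=1$.

\subsection{Dispersive shocks}

Von Neumann expected such oscillations to represent heat, and their average to be the entropy solution. Lax \cite{La} conjectured the opposite. For KdV with small dispersion the average was computed by Lax and Levermore \cite{LL}, and by Venakides \cite{Ve} for periodic data. For the Toda lattice see \cite{VDO,DM}. For non-integrable chains there are simulations and formal theories \cite{DHM,CHK,GMPR}. We know of no theorem that describes their profile after breaking, for any $\gamma<2$.

The obstacle is stability. In the units natural for KdV the breaking time is of order $M$, so Gronwall's lemma multiplies every error by at least $e^{cM}$. The errors, on the other hand, are only polynomially small.

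\subsection{Modes in different frames}

On a ring the two sound modes never separate: they cross about $N^\gamma$ times before they break. Cannizzaro, Gon\c calves, Misturini and Occelli \cite[Section 5]{CGMO} met the same difficulty for an exclusion process with two conservation laws. They proved, by a Riemann--Lebesgue lemma, that a product of modes travelling at different velocities disappears upon integration in time, except for a transport term proportional to the total mass. We take this idea as our starting point. We need it with a rate, and we obtain one by carrying out the time integration explicitly.

\subsection{Our contribution}

We prove that the reduction to two KdV equations remains valid through and beyond breaking for $6/7<\gamma<2$. For $\gamma>14/9$ it even captures the individual oscillations. We deduce that Lax's conjecture holds in this regime.

The main new tool is Theorem \ref{thm:stab}. It says that macroscopic averages of a KdV solution are stable under a forcing whose time integral is polynomially small. We replace the KdV flow by a long product of Darboux transformations. This product is given by a Wronskian, which is an integral of positive weights, and so its logarithm is a Lipschitz function of the potential.

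Several ingredients come from elsewhere. Comparing KdV with a commuting flow is the method of Killip and Vi\c san \cite{KV}. The Wronskian formula is Crum's \cite{Cr}, and the positivity argument is in the tradition of Karlin and McGregor \cite{KM}. Phase shifts between counter-propagating waves appear in \cite{WW}. For the a priori bounds we use Toda integrals as adiabatic invariants, as in \cite{GMMP}, together with sum rules of the type of \cite{KS,NPVY} and gap estimates in the spirit of \cite{MO}. Such bounds confine the energy to low modes, a subject studied in \cite{BP,BP2}; here they serve only as a tool.

We do not claim that $6/7$ is optimal, and amplitudes of order one remain open. We also do not recompute the zero-dispersion limit of KdV, which is the subject of \cite{LL,Ve}. Our proofs do not use those works.

\subsection{Outline}

Section \ref{sec:res} contains the statements. In Section \ref{sec:cross} we remove the crossed terms, and in Section \ref{sec:proof} we prove the main result. Section \ref{sec:stab} proves the stability principle and Section \ref{sec:apriori} the a priori bounds. Appendix \ref{app} describes the Toda integrals.

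\section{Statement of Results}\label{sec:res}

\subsection{The model}

Let $V$ be smooth, with $V(0)=V'(0)=0$ and $V''(0)=V'''(0)=1$. Any smooth potential with $V''(0)>0$ and $V'''(0)\ne0$ takes this form after subtracting an affine function and rescaling. The chain is
\begin{equation}\label{eq:chain}
\dot r_j=p_{j+1}-p_j,\qquad \dot p_j=V'(r_j)-V'(r_{j-1}),\qquad j\in\Z/N\Z .
\end{equation}
Fix $r^0,p^0\in C^\infty(\T)$, where $\T=\R/\Z$. Fix $\gamma\in(6/7,2)$ and set
\[
\delta=N^{-\gamma},\qquad \sigma=\sqrt\delta,\qquad M=N\sigma,\qquad h=1/M .
\]
The initial condition is $r_j(0)=\delta r^0(j/N)$ and $p_j(0)=\delta p^0((j-\frac12)/N)$. We write $\nabla f_j=f_{j+1}-f_j$, and $\av{\cdot}$ denotes the mean of a function over a period.

\subsection{Normal fields}

We observe each sound mode in its own frame:
\[
u_N^\pm(t,x)=-\delta^{-1}(r_j\mp p_j)(24Nt/\delta),\qquad j=\lfloor N(x\pm24t/\delta)\rfloor,\quad x\in\T .
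\]
Let $w_0^\pm=-(r^0\mp p^0)$, and let $w_h^\pm$ be the global smooth solution on $\T$ of
\begin{equation}\label{eq:kdv}
\partial_tw^\pm=\pm\Big(-h^2\partial_x^3w^\pm+6\big(w^\pm+\av{w_0^\mp}\big)\partial_xw^\pm\Big),\qquad w^\pm(0)=w_0^\pm .
\end{equation}
For $h=0$ and nonconstant $w_0^+$, the solution $w^+$ breaks at time $t_*=(6\max\partial_xw_0^+)^{-1}$.

\subsection{Main result}

\begin{thm}\label{thm:main}
Let $6/7<\gamma<2$ and $T>0$. For large $N$ the solution of \eqref{eq:chain} exists up to time $24TN^{1+\gamma}$, and the following hold.
\begin{itemize}
\item[(i)] For every $\eta>0$ there is $C$ such that, for all $g\in C^4(\T)$,
\[
\sup_{0\le t\le T}\Big|\int_\T g\,\big(u_N^\pm(t)-w_h^\pm(t)\big)\,dx\Big|\le C\|g\|_{C^4}N^{-\frac{3\gamma-2}{10}+\eta}.
\]
\item[(ii)] If $\gamma>14/9$, then $\sup_{0\le t\le T}\|u_N^\pm(t)-w_h^\pm(t)\|_{L^2(\T)}\to0$ as $N\to\infty$.
\end{itemize}
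\end{thm}

\begin{cor}\label{cor}
Let $w_0^+$ be nonconstant and $T>t_*$. No subsequence of $u_N^+$ converges, as distributions on $(0,T)\times\T$, to the entropy solution of \eqref{eq:kdv} with $h=0$.
\end{cor}

\begin{rem}
The constants are uniform for $r^0,p^0$ in bounded subsets of $C^\infty(\T)$. A chain with fixed ends, at rest with displacements $A\sin(\pi j/N)$, extends by odd reflection to a ring of $2N$ sites with $\gamma=1$. So (i) applies to the setting of \cite{FPU}, up to time $TN^2$ for any $T$.
\end{rem}

The proof uses three estimates. The first is proved in Section \ref{sec:apriori}, and is the only place where we need $\gamma>6/7$ rather than $\gamma>2/3$.

\begin{prop}\label{prop:apriori}
For all $d\ge0$ and $\eta>0$ there is $C$ such that, for large $N$ and up to time $24TN^{1+\gamma}$,
\[
\|\nabla^dr\|_\infty+\|\nabla^dp\|_\infty\le C\sigma^{2+d}N^\eta .
\]
\end{prop}

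For a smooth real $M$-periodic function $q$, let $E_0$ be the bottom of the spectrum of $-\partial_x^2+q$ on $\R$. Define $\Gamma(q)$ as $|E_0|$ plus the total length of the spectral gaps. The next lemma is also proved in Section \ref{sec:apriori}.

\begin{lem}\label{lem:hill}
Let $\ell\ge2$ be even and $M,\Lambda_0\ge1$. If $\|q\|_\infty+\|\partial_x^\ell q\|_\infty\le\Lambda_0$, then $\Gamma(q)\le C_\ell\Lambda_0^2M^{1/\ell}$.
\end{lem}

Finally, put $\cK(q)=-q'''+6qq'$. For $\Lambda\ge1$, let $\cA$ be the set of smooth real $M$-periodic $q$ with $\Gamma(q)\le\Lambda$ and $\av{q'^2}\le\Lambda^3$.

\begin{thm}[Stability principle]\label{thm:stab}
Let $M\ge1$, and let $q,\tilde q$ be smooth $M$-periodic solutions of
\[
\partial_\tau q=\cK(q)+R,\qquad \partial_\tau\tilde q=\cK(\tilde q),\qquad 0\le\tau\le TM .
\]
Assume that $\cA$ contains every $q(\tau)$ and the segment from $q(0)$ to $\tilde q(0)$. Set
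\[
\varepsilon=\|q(0)-\tilde q(0)\|_\infty+\int_0^{TM}\|R\|_\infty\,d\tau .
\]
Then, for every $\kappa\ge2\sqrt\Lambda$, every $M$-periodic $\chi\in C^4$ and every $\tau\le TM$,
\begin{equation}\label{eq:stab}
\big|\av{\chi\,(q-\tilde q)(\tau)}\big|\le C_T\Big(\frac{M\Lambda^3}{\kappa}\|\chi'\|_{C^3}+\varepsilon\kappa^4\big(\|\chi\|_\infty+M^2\|\chi''\|_\infty\big)\Big).
\end{equation}
\end{thm}

\section{Crossed terms}\label{sec:cross}

In this section we turn each mode into a solution of KdV with a small forcing. We use the variables $x=\sigma y$ and $\tau=\sigma^3\mathsf t/24$, where $y$ and $\mathsf t$ are the position and time of the chain. The period is then $M$, and $0\le\tau\le TM$. We write $g=\tO(A)$ if $\|\partial_x^dg\|_\infty\le C_{d,\eta}AN^\eta$ for all $d\ge0$ and $\eta>0$, uniformly in $\tau$.

\subsection{The equations for the two modes}

Let $\hat\Phi$ be smooth and even, equal to $1$ on $[-\frac12,\frac12]$ and supported in $[-1,1]$. Set $If(y)=\sum_jf_j\Phi(y-j)$. For each $d$,
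\[
\|\partial_y^dIf\|_\infty+\sup_j|If(j)-f_j|\le C_d\|\nabla^df\|_\infty ,
\]
because the corresponding Fourier multipliers, divided by $(e^{i\xi}-1)^d$, are smooth.

The function $(Ir)^2$ has frequencies in $[-2,2]$, so applying $I$ to its values on $\Z$ gives $\Phi*(Ir)^2$. By Proposition \ref{prop:apriori} and Bernstein's inequality, $I(r^2)-(Ir)^2$ and all its derivatives are smaller than any power of $\sigma$. Hence
\[
I V'(r)=Ir+\tfrac12(Ir)^2+\tO(\sigma^6).
\]

Define $U^\pm=-\sigma^{-2}\big(Ir(y)\mp Ip(y+\frac12)\big)$ and $c=24\sigma^{-2}$. Then $U^\pm=\tO(1)$. For a function $g=\tO(1)$,
\[
g(y+\tfrac12)-g(y-\tfrac12)=\sigma\partial_x\big(g+\tfrac{\sigma^2}{24}\partial_x^2g+\tO(\sigma^4)\big).
\]
Applying $I$ to \eqref{eq:chain}, we therefore obtain
\begin{equation}\label{eq:modes}
\partial_\tau U^\pm=\pm\partial_x\Big(-cU^\pm-\partial_x^2U^\pm+3(U^++U^-)^2+\tO(\sigma^2)\Big).
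\end{equation}
The masses $\mu^\pm=\av{U^\pm}$ are conserved. Up to errors smaller than any power of $N$, we have $U^\pm(0,x)=w_0^\pm(x/M)$ and $\mu^\pm=\av{w_0^\pm}$. The system is symmetric under exchanging the modes and reflecting $x$, so we only treat $U^+$.

\subsection{Only the mass survives}

The crossed terms in \eqref{eq:modes} are of order one. However, $U^-$ passes through the frame of $U^+$ at speed $2c$, so its time integral in that frame gains a factor $1/c$ once the mass is removed.

\begin{prop}\label{prop:cross}
There is an $M$-periodic function $q=\tO(1)$ such that
\begin{gather*}
\partial_\tau q=\cK(q)+\tO(\sigma^2),\qquad \|q(0)-w_0^+(\cdot/M)\|_\infty=\tO(\sigma^2),\\
U^+(\tau,x)=q\big(\tau,x-(c-6\mu^-)\tau\big)+\tO(\sigma^2M).
\end{gather*}
\end{prop}

\begin{proof}
Let $\Psi=\tO(M)$ be the periodic primitive of $U^--\mu^-$ with mean zero. By \eqref{eq:modes},
\begin{align*}
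(\partial_\tau+c\partial_x)U^+&=\tO(1),\\
(\partial_\tau+c\partial_x)U^-&=2c\,\partial_xU^-+\tO(1),\\
(\partial_\tau+c\partial_x)\Psi&=2c\,(U^--\mu^-)+\tO(1).
\end{align*}
Introduce
\[
\widetilde U=U^+-\frac3c\Big(U^+U^-+\frac12(U^-)^2\Big),\qquad X=x-(c-6\mu^-)\tau+\frac3c\Psi .
\]
The correction in $\widetilde U$ cancels the term $6(U^++U^-)\partial_xU^-$ of \eqref{eq:modes}. With $\mathcal Y=\partial_\tau+(c-6U^-)\partial_x$ we find
\[
\mathcal Y\widetilde U=\cK(\widetilde U)+\tO(\sigma^2),\qquad \mathcal YX=\tO(\sigma^2),\qquad \partial_xX=1+\tO(\sigma^2).
\]
Thus $X(\tau,\cdot)$ is a diffeomorphism which commutes with translation by $M$. Define $q$ by $q(\tau,X)=\widetilde U(\tau,x)$. The chain rule gives $q=\tO(1)$ and the equation for $q$. The other two claims follow from $\Psi/c=\tO(\sigma^2M)$; at time zero we also use that $w_0^+(\cdot/M)$ has slope $O(1/M)$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

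\subsection{Comparison with KdV}

Let $q$ be given by Proposition \ref{prop:cross}, and let $\tilde q$ solve $\partial_\tau\tilde q=\cK(\tilde q)$ with $\tilde q(0)=w_0^+(\cdot/M)$. Then
\[
w_h^+(t,x)=\tilde q\big(Mt,M(x+6\av{w_0^-}t)\big).
\]
By Propositions \ref{prop:apriori} and \ref{prop:cross}, the same formula with $q$ in place of $\tilde q$ gives $u_N^+$, up to a uniform error $\tO(\sigma+\sigma^2M)$.

Fix a small $\eta>0$ and put $\Lambda=N^\eta$. Lemma \ref{lem:hill}, with $\ell$ large, shows that the hypotheses of Theorem \ref{thm:stab} hold for large $N$, with $\varepsilon\lesssim\sigma^2MN^\eta$. Note that $\sigma^2M=N^{1-3\gamma/2}$.

For (i), take for $\chi$ a translate of $g(\cdot/M)$, and take $\kappa=(\sigma^2M)^{-1/5}$. The right-hand side of \eqref{eq:stab} is at most $C\|g\|_{C^4}N^{3\eta}(\sigma^2M)^{1/5}$. Since $\sigma\le(\sigma^2M)^{1/5}$, this proves (i).

For (ii), fix $\tau$ and let $\chi$ be the mollification of $(q-\tilde q)(\tau)$ at scale $\Lambda^{-3}$. By Lemma \ref{lem:iso} below, $q-\tilde q$ is $O(\Lambda)$ and its derivative has mean square $O(\Lambda^3)$. Hence $\|\chi\|_{C^4}\lesssim\Lambda^{13}$, and
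\[
\av{(q-\tilde q)^2}\le\av{\chi(q-\tilde q)}+C\Lambda^{-1/2}.
\]
With $\kappa=M\Lambda^{17}$, the bound \eqref{eq:stab} is $O(\Lambda^{-1}+\sigma^2M^7\Lambda^{82})$. Since $\sigma^2M^7=N^{7-9\gamma/2}$, this tends to zero if $\gamma>14/9$ and $\eta$ is small. \qed

\subsection{Proof of Corollary \ref{cor}}

After a change of frame we may take $\av{w_0^-}=0$. We drop the superscript $+$. By Theorem \ref{thm:main}, it suffices to exclude that $w_h$ converges weakly, along a subsequence, to the entropy solution $w$.

Suppose that it does. Along a further subsequence, $w_h^2$ converges to a measure $\nu$. The equation gives $3\partial_x\nu=\partial_tw=3\partial_xw^2$. As $\av{w_h^2}$ is conserved,
\[
\nu=w^2+e(t),\qquad e(t)=\av{w_0^2}-\av{w(t)^2}.
\]
Shocks dissipate energy, so $e(t)>0$ for $t>t_*$.

Let $E=\min w_0=w_0(y_0)$ and $x_0(t)=y_0-6Et$. The characteristic map $y\mapsto y-6tw_0(y)$ is monotone for $t\le t_*$ and has derivative $1$ at $y_0$. So there is $t_1\in(t_*,T)$ such that
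\[
0\le w(t,x)-E\le C|x-x_0(t)|^2\qquad\text{for } t\le t_1 .
\]
The spectrum of $-h^2\partial_x^2+w_h$ is conserved and lies above $E$. A positive Floquet solution at energy $E$ therefore gives a real periodic $m$ with $w_h-E=hm'+m^2$. Integrating by parts,
\[
\int_\T\tfrac12h^4m''^2+5h^2m^2m'^2+m^6=\int_\T\tfrac12h^2w_h'^2+(w_h-E)^3 .
\]
The right-hand side is conserved, so it is bounded uniformly in $h$ and $t$.

Let $\chi\ge0$ be a bump of height one and width $l$, centred at $x_0(t)$. Integration by parts and the Cauchy--Schwarz inequality give
\[
\int\chi^2(w_h-E)^2\le2\int\chi^2(h^2m'^2+m^4)\le C\Big(\int\chi^4m^2\Big)^{1/2}+O_l(h).
\]
Moreover $\int\chi^4m^2=\int\chi^4(w_h-E)+O_l(h)$. Integrate over $t\le t_1$, use the Cauchy--Schwarz inequality in time, and let $h\to0$. This yields $l\int_0^{t_1}e(t)\,dt\le Cl^{3/2}$, which is false for small $l$. \qed

\section{The stability principle}\label{sec:stab}

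Let $\cA^*$ be the set of smooth real $M$-periodic potentials with the same Floquet discriminant as some element of $\cA$. It is invariant under translations and under the KdV flow.

\begin{lem}\label{lem:iso}
If $q\in\cA^*$, then $\|q\|_\infty\le\Lambda$ and $\av{q'^2}\le5\Lambda^3$.
\end{lem}

\begin{proof}
The trace formula for Hill's operator \cite{MvM} reads
\[
q(x)=E_0+\sum_n\big(E_n^-+E_n^+-2\mu_n(x)\big),
\]
where $\mu_n(x)$ lies in the $n$-th closed gap $[E_n^-,E_n^+]$. Hence $\|q\|_\infty\le\Gamma(q)$. The second bound follows because $\av{\frac12q'^2+q^3}$ is a spectral invariant.
\end{proof}

\subsection{Darboux transformations}

Set $\kappa_k=\kappa+1/k$ for $k\ge1$. Let $q$ be smooth, not necessarily periodic, with $|q|\le\kappa^2/2$. The equation $\psi''=(q+\kappa_k^2)\psi$ has a positive solution which decays at $-\infty$, unique up to a constant. Its logarithmic derivative $m$ satisfies
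\[
m'+m^2=q+\kappa_k^2,\qquad \kappa/2\le m\le2\kappa .
\]
Define
\[
\cD_kq=q-2m'=-m'+m^2-\kappa_k^2 .
\]
The differential of $\cD_k$ at $q$ is
\begin{equation}\label{eq:lin}
\varphi\longmapsto-\varphi(x)+4m(x)\int_{-\infty}^xe^{-2\int_y^xm}\varphi(y)\,dy .
\end{equation}

If $q$ is periodic, so is $m$, and $\partial_x-m$ intertwines the Floquet solutions of $q$ and $\cD_kq$. Thus $\cD_k$ preserves $\cA^*$. On $\cA^*$ we have $|q|\le\kappa^2/4$, so the iterates
\[
q_k=\cD_k\cdots\cD_1q
\]
are defined for all $k$. We denote by $L_k$ the differential of $q\mapsto q_k$. It is a composition of operators \eqref{eq:lin}, and so it acts on all bounded functions.

Both Miura maps $m\mapsto\pm m'+m^2-\kappa_k^2$ send the vector field $-m'''+6(m^2-\kappa_k^2)m'$ to $\cK$. The linearisation $\mu\mapsto\mu'+2m\mu$ is injective on bounded functions. It follows that
\begin{equation}\label{eq:comm}
L_k\,\cK(q)=\cK(q_k).
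\end{equation}

Up to a translation, one Darboux transformation is a short time step of KdV.

\begin{lem}\label{lem:step}
For $q\in\cA^*$ and every $k\ge1$,
\[
\big|12\kappa_k^3\big\langle\chi\,\big((\cD_kq)(\cdot+\kappa_k^{-1})-q\big)\big\rangle-\av{\chi\,\cK(q)}\big|\le C\Lambda^3\kappa^{-1}\|\chi'\|_{C^3}.
\]
\end{lem}

\begin{proof}
Write $\kappa$ for $\kappa_k$ and put $v=m-\kappa$. Then
\[
q=2\kappa v+v'+v^2,\qquad q'=v''+2mv' .
\]
Solving these as linear equations for $v$ and $v'$, as in \eqref{eq:lin}, gives $|v|\lesssim\Lambda/\kappa$ and $\av{v'^2}\lesssim\Lambda^3/\kappa^2$. In particular,
\begin{equation}\label{eq:v}
\av{(2\kappa v-q)^2}^{1/2}\lesssim\Lambda^{3/2}/\kappa .
\end{equation}
The bracket in the statement equals $\av{(\chi(\cdot-\kappa^{-1})-\chi)q}+2\av{\chi'(\cdot-\kappa^{-1})v}$. By Taylor's formula, this is
\[
\Big\langle\chi'\Big(2v-\frac q\kappa\Big)+\chi''\Big(\frac q{2\kappa^2}-\frac{2v}\kappa\Big)+\chi'''\Big(\frac v{\kappa^2}-\frac q{6\kappa^3}\Big)\Big\rangle+O\big(\Lambda\kappa^{-4}\|\chi'\|_{C^3}\big).
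\]
Substitute $q=2\kappa v+v'+v^2$ and integrate the terms containing $v'$ by parts. The terms in $\chi''v$ cancel, and we are left with
\[
-\frac{\av{\chi'v^2}}\kappa+\frac{\av{\chi'''v}}{6\kappa^2}+O\big(\Lambda^2\kappa^{-4}\|\chi'\|_{C^3}\big).
\]
Multiply by $12\kappa^3$, and use \eqref{eq:v} and $\av{\chi\cK(q)}=\av{\chi'''q-3\chi'q^2}$.
\end{proof}

\subsection{Positivity}

Iterating \eqref{eq:lin} only gives $\|L_k\|\le C^k$. We now show that averages of $L_k\varphi$ grow polynomially in $k$.

Let $\psi_i$ be the positive solution of $\psi''=(q+\kappa_i^2)\psi$ which decays at $-\infty$, and let $W_k$ be the Wronskian of $\psi_1,\dots,\psi_k$. By Crum's formula \cite{Cr}, $W_k$ does not vanish and
\[
q_k=q-2(\log|W_k|)'' .
\]

\begin{lem}\label{lem:pos}
Let $q\in\cA^*$ and $\varphi\in C_c^\infty(\R)$. Replace $q$ by $q+\vartheta\varphi$, and normalise the $\psi_i$ to be independent of $\vartheta$ to the left of the support of $\varphi$. Then
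\[
\big|\partial_\vartheta\log|W_k(x)|\big|\le k\kappa^{-1}\|\varphi\|_{L^1}\qquad\text{at }\vartheta=0,\text{ for all }x .
\]
\end{lem}

\begin{proof}
For $x_1<\dots<x_k$, let $D_k(x_1,\dots,x_k)=\det[\psi_i(x_l)]_{i,l\le k}$. Write $\psi=\psi_k$. For $i<k$,
\[
(\psi_i/\psi)'(z)=(\kappa_i^2-\kappa_k^2)\,\psi(z)^{-2}\int_{-\infty}^z\psi_i\psi .
\]
Factor $\psi(x_l)$ out of the $l$-th column and subtract consecutive columns. Insert the last identity and subtract consecutive columns once more. This gives
\[
D_k(x)=c_k\prod_{l\le k}\psi(x_l)\iint\prod_{l<k}\frac{\psi(y_l)}{\psi(z_l)^2}\;D_{k-1}(y)\,dy\,dz .
\]
The integral is over $x_l<z_l<x_{l+1}$ and $z_{l-1}<y_l<z_l$, with $z_0=-\infty$. The constant $c_k\ne0$ depends only on the $\kappa_i$.

For fixed $y$, the variable $z_l$ ranges over $(\alpha_l,\beta_l)$, where
\[
\alpha_l=\max(x_l,y_l),\qquad \beta_l=\min(x_{l+1},y_{l+1}),\qquad y_k=+\infty .
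\]
Put also $\beta_0=\min(x_1,y_1)$. The points $\beta_0,\alpha_1,\beta_1,\dots,\alpha_{k-1},\beta_{k-1}$ are a rearrangement of the $x_l$ and $y_l$. Integrating out $z$,
\begin{equation}\label{eq:interlace}
D_k(x)=c_k\int_{\{\alpha_l<\beta_l\ \forall l\}}\psi(\beta_0)\prod_{l=1}^{k-1}S(\alpha_l,\beta_l)\;D_{k-1}(y)\,dy .
\end{equation}
Here $S(\alpha,\beta)=\psi(\alpha)\psi(\beta)\int_\alpha^\beta\psi^{-2}>0$ is the value at $\beta$ of the solution which vanishes at $\alpha$ with slope one. By induction, $D_k$ is a constant times an integral of products of positive factors.

By variation of constants,
\[
\partial_\vartheta\log S(\alpha,\beta)=\int_\alpha^\beta G(y,y)\varphi(y)\,dy ,
\]
where $G$ is the Dirichlet Green function of $-\partial_x^2+q+\vartheta\varphi+\kappa_k^2$ on $(\alpha,\beta)$. The same formula holds for $\psi(\beta_0)$, with the interval $(-\infty,\beta_0)$. For small $\vartheta$ the potential is at least $\kappa^2/4$, so $0\le G(y,y)\le1/\kappa$.

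The intervals occurring in \eqref{eq:interlace} are disjoint. Hence the kernel in \eqref{eq:interlace} changes by a factor between $\exp(\pm|\vartheta|\|\varphi\|_{L^1}/\kappa)$, and so does $D_1=\psi_1$. By induction, $D_k$ changes by a factor between $\exp(\pm k|\vartheta|\|\varphi\|_{L^1}/\kappa)$. Divide by the Vandermonde determinant of the $x_l$ and let all $x_l\to x$.
\end{proof}

\begin{lem}\label{lem:lip}
For $q\in\cA^*$ and smooth $M$-periodic $\varphi$,
\[
|\av{\chi\,L_k\varphi}|\le C\Big(1+\frac k{\kappa M}\Big)^2\big(\|\chi\|_\infty+M^2\|\chi''\|_\infty\big)\|\varphi\|_\infty .
\]
\end{lem}

\begin{proof}
Assume $\|\varphi\|_\infty=1$. Choose $\omega\in C_c^\infty(-1,1)$ whose integer translates sum to one, and put $\chi_M=M^{-1}\chi\,\omega(\cdot/M)$. Then $\av{\chi L_k\varphi}=\int_\R\chi_ML_k\varphi$, and
\[
\|\chi_M\|_{L^1}+M^2\|\chi_M''\|_{L^1}\lesssim\|\chi\|_\infty+M^2\|\chi''\|_\infty .
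\]
Let $y_0=-M-6k/\kappa$. Split $\varphi=\varphi_1+\varphi_2+\varphi_3$ smoothly, with $|\varphi_i|\le1$ and with supports in $(-\infty,y_0]$, $[y_0-1,M+1]$ and $[M,\infty)$ respectively.

By \eqref{eq:lin}, $L_k\varphi_3$ vanishes on the support of $\chi_M$.

Since $\kappa/2\le m\le2\kappa$, the operator \eqref{eq:lin} maps functions bounded by $e^{-\kappa(x-y_0)/2}$ to functions bounded by $17e^{-\kappa(x-y_0)/2}$. Hence $|L_k\varphi_1|\le17^ke^{-3k}\le1$ on the support of $\chi_M$.

Finally, $L_k\varphi_2=\varphi_2-2(\partial_\vartheta\log|W_k|)''$. Integrating by parts twice and using Lemma \ref{lem:pos},
\[
\Big|\int\chi_ML_k\varphi_2\Big|\le\|\chi_M\|_{L^1}+2\|\chi_M''\|_{L^1}\,\frac k\kappa\Big(4M+\frac{6k}\kappa\Big).\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thm:stab}}

Put $\xi_k=\sum_{i\le k}\kappa_i^{-1}$ and $\nu_k=12\kappa_{k+1}^3$, and define
\[
F_k(\tau)=\av{\chi\,q_k(\tau,\cdot+\xi_k)} .
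\]
These functions are bounded uniformly in $k$. By \eqref{eq:comm}, $\partial_\tau q_k=\cK(q_k)+L_kR$. Write $|\chi|_M=\|\chi\|_\infty+M^2\|\chi''\|_\infty$. Lemmas \ref{lem:step} and \ref{lem:lip} give
\[
\big|\partial_\tau F_k-\nu_k(F_{k+1}-F_k)\big|\lesssim\frac{\Lambda^3}\kappa\|\chi'\|_{C^3}+\Big(1+\frac k{\kappa M}\Big)^2|\chi|_M\|R\|_\infty .
\]

Let $Z$ be the birth process which starts at $0$ and jumps from $k$ to $k+1$ at rate $\nu_k$. The rates are $O(\kappa^3)$, so
\[
\mathbb E\Big(1+\frac{Z(\tau)}{\kappa M}\Big)^2\le C_T\kappa^4\qquad\text{for }\tau\le TM .
\]
Differentiate $\mathbb E\,F_{Z(\tau-\tau')}(\tau')$ in $\tau'$ and integrate from $0$ to $\tau$. This shows that $|F_0(\tau)-\mathbb E\,F_{Z(\tau)}(0)|$ is bounded by the right-hand side of \eqref{eq:stab}. The same holds for the functions $\widetilde F_k$ built from $\tilde q$.

Applying Lemma \ref{lem:lip} along the segment between the initial data,
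\[
\mathbb E\,|F_{Z(\tau)}(0)-\widetilde F_{Z(\tau)}(0)|\le C_T\,\varepsilon\kappa^4|\chi|_M .
\]
Since $F_0-\widetilde F_0=\av{\chi(q-\tilde q)}$, the proof is complete. \qed

\section{A priori bounds}\label{sec:apriori}

Set $a_j=e^{r_j/2}$, $b_j=-p_j$, $\alpha_j=a_j-1$ and $f=(\alpha,b)$. In this section $\|\cdot\|$ is the $\ell^2$ norm over one period. Let $J$ be the periodic Jacobi operator on $\ell^2(\Z)$ with diagonal $b$ and off-diagonal $a$, and let $J_0$ correspond to $f=0$. With $e(r)=V'(r)-e^r+1=O(r^3)$, the chain reads
\begin{equation}\label{eq:lax}
\dot J=[P,J]+\operatorname{diag}(\varphi),\qquad \varphi_j=e(r_{j-1})-e(r_j),
\end{equation}
where $P$ is the antisymmetric operator of the Toda Lax pair. We refer to \cite{Te} for standard facts on periodic Jacobi operators.

\subsection{Toda integrals}

Let $\Sigma$ be the spectrum of $J$. Let $\mathsf n$ be its density of states and $\cL\ge0$ its Lyapunov exponent. By Thouless' formula,
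\[
\cL(\lambda)=\int\log|\lambda-E|\,d\mathsf n(E)-N^{-1}\sum_j\log a_j .
\]
Expand $w(z)=(2-z^2-z^{-2})^{\ell+1}=\sum_nw_nz^n$. Let $H_\ell$ be the constant term at $z=0$ of $w(z)\Omega(z)$, where
\[
\Omega(z)=\sum_{j=1}^N\Big([\log(1+z^2-zJ)]_{jj}-\log a_j\Big).
\]
Equivalently, $H_\ell=N\int Q\,d\mathsf n-w_0\sum_j\log a_j$, where $Q$ is the polynomial defined by
\[
Q(2\cosh t)=-2\sum_{n\ge1}\frac{w_n}n\cosh(nt).
\]
In particular, $H_\ell$ is conserved by the Toda flow.

Integrate the Fourier series of $\theta\mapsto\log|2\cos\theta-E|$ against $w(e^{i\theta})=(2\sin\theta)^{2\ell+2}$. Together with Thouless' formula this gives the sum rule
\begin{equation}\label{eq:sum}
\frac{H_\ell}N=\frac1\pi\int_0^\pi\cL(2\cos\theta)(2\sin\theta)^{2\ell+2}d\theta+(-1)^\ell\int_{|E|>2}\int_0^{\operatorname{arcosh}(|E|/2)}(2\sinh t)^{2\ell+2}dt\,d\mathsf n(E).
\end{equation}
Thus $H_\ell\ge0$ for even $\ell$. The next lemma is proved in Appendix \ref{app}.

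\begin{lem}\label{lem:struct}
Let $\ell\ge2$. Then $H_\ell$ is the sum of $\frac12\|\nabla^\ell b\|^2+2\|\nabla^\ell\alpha\|^2$, of $\sum_jG(\alpha_j)$ with $G(\alpha)=O(\alpha^{\ell+2})$, and of a finite linear combination, independent of $N$, of terms
\begin{equation}\label{eq:term}
\sum_j\prod_{i=1}^n(\nabla^{d_i}g_i)_{j+l_i},
\end{equation}
where $g_i\in\{\alpha,b\}$, $n\ge3$ and $\sum_id_i=\max(2\ell+4-2n,0)$.
\end{lem}

We use the Gagliardo--Nirenberg inequalities on the ring, and the product and composition estimates which follow from them. Their constants do not depend on $N$; the discrete inequalities follow from the continuous ones by spline interpolation.

Given a small $s>0$ and any $X>0$, put
\[
|g|_\ell=\|\nabla^\ell g\|+s^\ell\|g\|,\qquad \nn g=\max\big(s^{-2}\|g\|_\infty,\ X^{-1}|g|_\ell\big).
\]
For $d/\ell\le\vartheta\le1$ we have
\[
\|\nabla^dg\|_{2/\vartheta}\lesssim s^{2+d}(s^{-\ell-2}X)^\vartheta\,\nn g .
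\]
Consider a term \eqref{eq:term} with arbitrary sequences $g_i$, with $n\ge2$ and $D=\sum_id_i\le2\ell$. After summation by parts, all $d_i\le\ell$. H\"older's inequality with $\sum_i\vartheta_i=2$ then bounds the term by
\begin{equation}\label{eq:moser}
Cs^{2n+D-2\ell-4}X^2\prod_i\nn{g_i}.
\end{equation}

Suppose that $\|f\|_\infty\le s^2$. Using \eqref{eq:moser} with $\ell-1$ in place of $\ell$, the non-quadratic part of $H_\ell$ is $O(s^2|f|_{\ell-1}^2)$. By interpolation,
\begin{equation}\label{eq:coer}
\tfrac14\|\nabla^\ell f\|^2-Cs^{2\ell}\|f\|^2\le H_\ell\le C|f|_\ell^2 .
\end{equation}

\subsection{Gap lengths}

Let $A=\min\Sigma$ and $B=\max\Sigma$, and put
\[
\Gamma(J)=|A+2|+|B-2|+\big|[A,B]\setminus\Sigma\big| .
\]
On the interior of $\Sigma$, the boundary values of $G_{jj}(\lambda)=(\lambda-J)^{-1}_{jj}$ are purely imaginary. Let $G^0_{jj}$ be the corresponding function for $J_0$. Then $\log(G_{jj}/G^0_{jj})$ is the Cauchy transform of a bounded function supported on a set of measure at most $\Gamma(J)$. Comparing the first two coefficients at $\lambda=\infty$, we obtain, for bounded $f$,
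\begin{equation}\label{eq:trace}
|b_j|+|a_j^2+a_{j-1}^2-2|\lesssim\Gamma(J).
\end{equation}

\begin{lem}\label{lem:gap}
Let $\ell\ge2$ be even, $0<\vartheta\le1$ and $Ns\ge1$, with $s$ small. Suppose that $\|f\|_\infty\le s^2$, and that $|A+2|$ and $|B-2|$ are at most $\vartheta^2s^2$. Then
\[
\Gamma(J)\le C_\ell s^2\Big(\vartheta^2+\vartheta^{-\ell}\big(s^{-2\ell-3}H_\ell\big)^{1/2}\Big).
\]
\end{lem}

\begin{proof}
Write $E=\frac{A+B}2+\frac{B-A}2\cos\theta$. The function $\cL$ is the Green function of $\mathbb C\setminus\Sigma$, and $\Sigma\subset[A,B]$. Hence $\cL\ge|\operatorname{Im}\theta|$ for all complex $\theta$. It is harmonic across each gap. By the mean value property, its value at a point of a gap is at least $2/\pi$ times the distance, in the variable $\theta$, to the ends of that gap.

For $\varrho=2^i\vartheta s$ with $i\ge1$, let $I_\varrho=\{E:\varrho^2\le2-|E|\le4\varrho^2\}$. On $I_\varrho$ we have $|dE|\asymp\varrho\,|d\theta|$, and the same holds for the angle used in \eqref{eq:sum}. So the integral of $\cL\,dE$ over a component of $I_\varrho\setminus\Sigma$ of length $l$ is at least a constant times $l^2/\varrho$. By \eqref{eq:sum}, the lengths of these components satisfy
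\[
\sum l^2\lesssim N^{-1}\varrho^{-2\ell}H_\ell .
\]
The ends of the gaps are $2N$-periodic eigenvalues, and $\|J-J_0\|\le3s^2$. By the min-max principle there are $O(N(\varrho+s))$ components. The Cauchy--Schwarz inequality gives
\[
\sum l\lesssim\big((\varrho+s)H_\ell\big)^{1/2}\varrho^{-\ell}.
\]
Now sum over $i$. The part of $[A,B]$ not covered by the $I_\varrho$ has measure $O(\vartheta^2s^2)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:hill}]
Discretise with mesh $d=M/N'$, taking $a_j=1$ and $b_j=-d^2q(jd)$ on a ring of $N'$ sites. By \eqref{eq:coer} with $s^2=d^2\Lambda_0$,
\[
H_\ell\lesssim Md^{2\ell+3}\Lambda_0^{\ell+2}.
\]
Apply Lemma \ref{lem:gap} with $\vartheta=1$ and $s^2=d^2\Lambda_0^2M^{1/\ell}$. For this $s$ we have $H_\ell\lesssim s^{2\ell+3}$, so $d^{-2}\Gamma(J)\lesssim\Lambda_0^2M^{1/\ell}$.

As $N'\to\infty$, each periodic or antiperiodic eigenvalue of $d^{-2}(2-J)$ converges to the corresponding one of $-\partial_x^2+q$. Fatou's lemma concludes the proof.
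\end{proof}

\subsection{Proof of Proposition \ref{prop:apriori}}

Since $\gamma>6/7$, for all small $\eta>0$ we have
\begin{equation}\label{eq:regime}
\sigma^2M^{3/2+6\eta}\to0 .
\end{equation}
Fix such an $\eta$ and an even $\ell\ge\max(2,1/\eta)$. Put
\[
s=\sigma M^\eta,\qquad Y_k=s^k\sigma^2\sqrt N,\qquad T_N=24TM\sigma^{-3}.
\]
Then $s^{-k-3/2}Y_k\le M^{1/2}$ and $T_Ns^5M^\eta\lesssim\sigma^2M^{1+6\eta}$.

Consider the largest time interval, starting at $0$ and contained in $[0,T_N]$, on which
\begin{equation}\label{eq:boot}
\|f\|_\infty\le s^2,\qquad |f|_{\ell+1}\le C_1Y_{\ell+1}.
\end{equation}
Here $C_1$ is a large constant. We will improve both bounds.

On this interval, conservation of energy gives $\|f\|\lesssim Y_0$, with a constant independent of $C_1$. By interpolation, $|f|_k\lesssim Y_k$ for $k\le\ell+1$, and
\begin{equation}\label{eq:sup}
\|\nabla^df\|_\infty\lesssim s^{2+d}M^{d/(2\ell+1)}\le s^{2+d}M^{\eta d}\qquad(d\le\ell).
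\end{equation}
At time zero, \eqref{eq:coer} with $s\asymp\sigma$ gives $|H_k|\lesssim N\sigma^{2k+4}$ for $k\ge2$. By \eqref{eq:lax}, $\dot H_k$ is the derivative of $H_k$ with respect to $b$ in the direction $\varphi$.

\medskip\noindent\emph{Step 1: the top derivative.}
Let $k=\ell+1$. We have $\|e(r)\|_\infty\lesssim s^6$ and $|e(r)|_k\lesssim s^4Y_k$. So, by \eqref{eq:moser}, the terms \eqref{eq:term} contribute $O(s^5Y_k^2)$ to $\dot H_k$. Since $\dot r=-\nabla b$, the quadratic part contributes
\[
\sum\nabla^kb\,\nabla^k\varphi=-\sum\nabla^k\dot r\;\nabla^ke(r).
\]
Write $\nabla e(r)=\mathsf c\,\nabla r$, where $\mathsf c_j$ is a smooth function of $(r_j,r_{j+1})$ which vanishes to second order at zero. By the Leibniz rule and \eqref{eq:sup},
\[
\nabla^ke(r)=\mathsf c\,\nabla^kr+\mathsf q,\qquad \|\nabla\mathsf q\|\lesssim s^2\|\nabla f\|_\infty|f|_k\lesssim s^5M^\eta Y_k,\qquad |\dot{\mathsf c}|\lesssim s^5M^\eta .
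\]
Summing by parts in the term containing $\mathsf q$, we obtain
\[
\Big|\frac d{d\mathsf t}\Big(H_k+\frac12\sum\mathsf c\,(\nabla^kr)^2\Big)\Big|\lesssim s^5M^\eta Y_k^2 .
\]
Since $\mathsf c=O(s^4)$, \eqref{eq:regime} gives $H_k=o(Y_k^2)$. By \eqref{eq:coer}, $|f|_k\le CY_k$ for large $N$, with $C$ independent of $C_1$. This improves the second bound in \eqref{eq:boot}.

\medskip\noindent\emph{Step 2: a sharper bound on $H_\ell$.}
Use the norm $\nn\cdot$ with index $\ell$ and $X=Y_\ell$. Then $\nn f\lesssim1$ and $\nn\varphi\lesssim s^5M^\eta$. If $\varphi\neq0$, consider
\[
g(\vartheta)=H_\ell\big(\alpha,\ b+\vartheta\varphi/\nn\varphi\big).
\]
This is a polynomial in $\vartheta$. Its coefficients are $O(Y_\ell^2)$ by \eqref{eq:moser}, and it is nonnegative by \eqref{eq:sum}. Therefore $|g'(0)|\lesssim Y_\ell\,g(0)^{1/2}$, which means
\[
|\dot H_\ell|\lesssim s^5M^\eta Y_\ell H_\ell^{1/2}.
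\]
Integrating in time, and using \eqref{eq:regime} and $\ell\eta\ge1$,
\[
\big(s^{-2\ell-3}H_\ell\big)^{1/2}\lesssim M^{1/2-\eta(\ell+3/2)}+\sigma^2M^{3/2+6\eta}\longrightarrow0 .
\]

\medskip\noindent\emph{Step 3: the uniform bound.}
By \eqref{eq:lax}, the ends of the spectrum move at speed at most $\|\varphi\|_\infty\lesssim s^7M^\eta$. Hence
\[
|A+2|+|B-2|\lesssim\sigma^2+T_Ns^7M^\eta=o(s^2).
\]
Lemma \ref{lem:gap}, with $\vartheta$ arbitrarily small, and Step 2 give $\Gamma(J)=o(s^2)$. By \eqref{eq:sup} and \eqref{eq:regime}, also $\|\nabla\alpha\|_\infty=o(s^2)$. Then \eqref{eq:trace} yields $\|f\|_\infty=o(s^2)$.

\medskip
Thus \eqref{eq:boot} and \eqref{eq:sup} hold on all of $[0,T_N]$. Since $\eta$ can be taken arbitrarily small and $\ell$ arbitrarily large, the proposition follows. \qed

\appendix
\section{Structure of the Toda integrals}\label{app}

We prove Lemma \ref{lem:struct}. Put $\lambda=z+z^{-1}$. The operator $G_0=(\lambda-J_0)^{-1}$ has kernel $z^{|j-l|}/(z^{-1}-z)$. With $\operatorname{tr}$ denoting the trace over one period,
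\[
\Omega=\sum_{n\ge1}\Omega_n,\qquad \Omega_n=-\frac1n\operatorname{tr}\big(G_0(J-J_0)\big)^n+\frac{(-1)^n}n\sum_j\alpha_j^n .
\]
We will use that a Laurent polynomial which is odd under $z\mapsto1/z$ has no constant term.

\medskip\noindent\emph{The linear and quadratic parts.}
We have $\Omega_1=-(z^{-1}-z)^{-1}\sum_j(b_j+\lambda\alpha_j)$. So $w\Omega_1$ is such a Laurent polynomial, and it does not contribute. Next, up to odd powers of $z$,
\[
w\Omega_2=\frac12(2-z^2-z^{-2})^\ell\Big(\sum_{j=1}^N\sum_{l\in\Z}z^{2|j-l|}(b_jb_l+4\alpha_j\alpha_l)+(z^2-z^{-2})\sum_j\alpha_j^2\Big).
\]
Its constant term is $\frac12\|\nabla^\ell b\|^2+2\|\nabla^\ell\alpha\|^2$.

\medskip\noindent\emph{The parts of degree $n\ge\ell+2$.}
The function $H_\ell+w_0\sum_j\log a_j$ is a local polynomial in $f$. So these parts give finitely many terms \eqref{eq:term} without derivatives, and the tail $G$ of the logarithm.

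\medskip\noindent\emph{The parts of degree $3\le n\le\ell+1$.}
The trace in $\Omega_n$ is a sum of $n$-linear forms, one for each choice of $\alpha$ or $b$ in each factor. At frequencies $\xi_1,\dots,\xi_n$ with sum zero, such a form has the symbol
\[
\frac1{2\pi}\int_{-\pi}^\pi\prod_{i=1}^n\frac{v_i}{\lambda-2\cos(\theta+\eta_i)}\,d\theta,\qquad \eta_i=\xi_1+\dots+\xi_i .
\]
Here $v_i=1$ for a factor $b$, and $v_i=e^{i(\theta+\eta_{i-1})}+e^{-i(\theta+\eta_i)}$ for a factor $\alpha$.

As $u=e^{i\theta}$ tends to $0$ or $\infty$, the integrand tends to $(-1)^n$ if all the factors are $\alpha$, and to $0$ otherwise. The second term of $\Omega_n$ subtracts exactly this constant.

After this subtraction, take a Taylor coefficient of order $d$ at $\xi=0$. Its integrand is a rational function of $u$ which vanishes at $0$ and $\infty$ and has poles only at $z$ and $1/z$. The integral is therefore a residue $\varrho(z)$, which is a rational function with poles only at $0$, $\pm1$ and $\infty$. The two residues add up to zero, so $\varrho(1/z)=-\varrho(z)$.

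As $z\uparrow1$, the integrand is $O\big((1-z+|\theta|)^{-2n-d}\big)$. Hence $\varrho$ has a pole of order at most $2n+d-1$ at $1$, and likewise at $-1$. The function $w$ has zeros of order $2\ell+2$ at $\pm1$. If $d<2\ell+4-2n$, then $w\varrho$ is a Laurent polynomial which is odd under $z\mapsto1/z$, and its constant term vanishes.

Thus the symbols of the $n$-linear part of $H_\ell$ are trigonometric polynomials in $\xi_2,\dots,\xi_n$ which vanish to order $D=2\ell+4-2n$ at the origin. Such a polynomial is a combination of products $\prod_i(e^{i\xi_i}-1)^{d_i}$ with $\sum_id_i=D$, whose coefficients are trigonometric polynomials. This is the form \eqref{eq:term}. \qed

\end{document}
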